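\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Z{{\mathbb{Z}}}
\def\C{{\mathbb{C}}}
\def\P{{\mathbb{P}}}
\def\OO{{\mathcal{O}}}
\def\HH{{\mathcal{H}}}
\def\VV{{\mathcal{V}}}
\def\SL{{\mathcal{S}}}
\def\eps{\varepsilon}

\begin{document}
\title[The exact range of Chern slopes]{The exact range of Chern slopes for a given fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every fundamental group $G$ of a nonsingular complex projective surface, we find all accumulation points of the Chern slopes $c_1^2/c_2$ of minimal surfaces of general type with topological fundamental group $G$. They form an interval $[\sigma(G),3]$, where $\sigma(G)$ is $1/5$, $2/7$, $1/3$, $2/5$, $7/17$ or $1/2$, and we list the groups giving each value.
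\end{abstract}

\maketitle

%----------------------------------------------------------------
\section{Introduction}\label{intro}

Call a group \emph{projective} if it is the topological fundamental group of a nonsingular complex projective surface. This class contains all finite groups \cite{S58} and, according to a recent preprint \cite{HW26}, also infinite groups with no nontrivial finite quotient. For a projective group $G$, let $\SL(G)$ be the set of Chern slopes $c_1^2(S)/c_2(S)$ of minimal surfaces of general type with $\pi_1(S)\simeq G$. The basic geographical question is: \textit{Where exactly does $\SL(G)$ accumulate?}

\vspace{0.3cm}

The Noether and Bogomolov--Miyaoka--Yau inequalities confine the answer to $[1/5,3]$, and for the trivial group the whole interval occurs (see \cite{P81,RU15}). Troncoso and Urz\'ua \cite{TU19} proved that $\SL(G)$ is dense in $[1,3]$ for every $G$, and left the range $[1/3,1]$ open. Falla Luza \cite{FL26} extended their interval to $[1/2,3]$.

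\vspace{0.3cm}

Below $1/2$, that is, for $K^2<4\chi$, the answer depends on $G$. There Reid's conjecture predicts that $G$ is finite or commensurable with the group of a curve \cite[p.~294]{BHPV04}. When $S$ has an irregular \'etale cover, the theorems of Pardini \cite{Par05} and Xiao \cite{X87} control the profinite completion of $G$. The conjecture says nothing about which finite groups occur, and the bound of Mendes Lopes and Pardini \cite{MP07} on their order requires slope less than $1/3$. In this article we answer the question for all groups.

For $b,k\geq0$ put
$$\Pi_b(m^k)=\Big\langle \alpha_1,\beta_1,\dots,\alpha_b,\beta_b,\gamma_1,\dots,\gamma_k \ \Big|\ \gamma_i^m=\prod[\alpha_i,\beta_i]\prod\gamma_i=1\Big\rangle,$$
and write $\Pi_b$ when $k=0$. For $b\geq1$, let $\widetilde\Pi_b$ be the nonsplit central extension of $\Pi_b$ by $\Z/2$. Define $\lambda(G)$ and $\sigma(G)$ by the \emph{first} row of the following table which contains $G$.
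$$\renewcommand{\arraystretch}{1.2}
\begin{array}{l|c|c}
G&\lambda(G)&\sigma(G)\\ \hline
\Pi_b&2&1/5\\
\Pi_b(2^k)&8/3&2/7\\
\Pi_b\times\Z/2&3&1/3\\
\Pi_b(3^k)&24/7&2/5\\
\Pi_b(2^k)\times\Z/2\ \text{ or }\ \widetilde\Pi_b&7/2&7/17\\
\text{any other projective group}&4&1/2
\end{array}$$
Here $\sigma=\lambda/(12-\lambda)$ is the Chern slope of a surface with $K^2=\lambda\chi$.

\begin{theorem}\label{main}
For every projective group $G$, the set of accumulation points of $\SL(G)$ is exactly the interval $[\sigma(G),3]$.
\end{theorem}

For instance, exactly five finite groups have slopes accumulating below $1/2$. They are $1$, $\Z/2$, $(\Z/2)^2$, $\Z/3$ and $(\Z/2)^3$, with endpoints $1/5$, $2/7$, $2/7$, $2/5$ and $7/17$. The lower bound is uniform in $G$ (Theorem \ref{lower}). Thus, for each $\eps>0$ and outside finitely many families, a surface of slope at most $1/2-\eps$ has its topological fundamental group in the first five rows, and so it satisfies Reid's conjecture. We do not prove that conjecture for the remaining surfaces.

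\vspace{0.3cm}

The proof has four steps. Reid \cite{R90} proposed to study surfaces with $K^2<4\chi$ through the quadrics containing the canonical image, and this leads to a conjecture of Eisenbud and Harris on finite sets of points (see \cite{H82,Pe08}). In Section \ref{quadrics} we prove the statement of this kind that we need, by counting Koszul cycles. In Section \ref{pencils} we deduce that a surface with $K^2\leq(4-\eps)\chi$ and $\chi$ large has a hyperelliptic or trigonal fibration of bounded genus. In Section \ref{vertical} we find the possible fundamental groups of such a fibration, with a slope bound for each. Xiao's theorem \cite{X87} sees only finite quotients, so we complement it with a Clifford inequality on infinite covers. In Section \ref{constructions} we build cyclic covers of ruled surfaces which fill the interval $[\sigma(G),1/2]$. The range $[1/2,3]$ is due to \cite{TU19,FL26}. We end with a question on the slopes below $\sigma(G)$.

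%----------------------------------------------------------------
\section{Quadrics through points in symmetric position}\label{quadrics}

We work over $\C$. The following is a variant of a notion used in \cite{Pe08}.

\begin{definition}
A finite set $\Gamma$ spanning $\P^{v-1}$ is \emph{symmetric} if every permutation of $\Gamma$ is induced by a field automorphism of $\C$ acting on the coordinates.
\end{definition}

An algebraic property of an ordered subset of such a $\Gamma$ depends only on its cardinality. We use this with the words ``by symmetry''. For example, any $v$ points of $\Gamma$ are independent. A very general zero-dimensional linear section of an irreducible nondegenerate variety is symmetric, because its monodromy group is the full symmetric group \cite[III.1]{ACGH85}.

After trivializing $\OO(1)$, we regard the space $V$ of linear forms as a subspace of the algebra $\C^\Gamma$, with powers $V^2,V^3\subset\C^\Gamma$.

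\begin{theorem}\label{hull}
Let $\Gamma\subset\P^{v-1}$ be a symmetric set of $d$ points, and let $t=\lceil\sqrt{2d}\,\rceil$. Assume that $d+2t+3\leq4v$, and that there are nonzero numbers $\omega_p$ with $\sum_{p\in\Gamma}\omega_pu(p)=0$ for all $u\in V^3$. Then no point of $\Gamma$ is isolated in the scheme $Q$ cut out by the quadrics containing $\Gamma$.
\end{theorem}

For the rest of this section we suppose that one, and hence every, point of $\Gamma$ is isolated in $Q$. Put $h=\dim V^2$. The spaces $V$ and $V^2$ are orthogonal for a nondegenerate form on $\C^\Gamma$, so $v\leq h\leq d-v$. In particular $2\leq t\leq v-2$. By symmetry, $V^2$ restricts injectively to any $h$ points. Fix points $p_0,\dots,p_{v-1}\in\Gamma$ and dual coordinates $x_0,\dots,x_{v-1}$.

\begin{lemma}\label{curvilinear}
There is $\mu\geq1$ such that $\OO_{Q,p}\simeq\C[s]/(s^\mu)$ for all $p\in\Gamma$. If $\mu\geq2$, then each $x_i$ with $i\geq1$ has order one at $p_0$.
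\end{lemma}

\begin{proof}
Let $1\leq i<k$. The space $x_iV+x_kV$ vanishes at $v-2$ of the chosen points, so its dimension is at most $h-v+2$. Hence the pairs $(\ell,\ell')$ with $x_i\ell+x_k\ell'=0$ on $\Gamma$ form a space of dimension at least $3v-h-2>4$. Some pair does not vanish at all those $v-2$ points, and by symmetry some pair does not vanish at $p_0$. So $x_i$ and $x_k$ are dependent in the cotangent space of $Q$ at $p_0$, which therefore has dimension at most one. The other assertions follow by symmetry.
\end{proof}

Let $A=\{p_0,p_{t+1},\dots,p_{v-1}\}$ and $\Gamma'=\Gamma\setminus A$. Thus $|A|=v-t$, and the forms vanishing on $A$ are $V_A=\langle x_1,\dots,x_t\rangle$. Let $Z\subset Q$ be the finite scheme supported on $\Gamma$ which is reduced along $\Gamma'$ and equal to $Q$ along $A$. We now view $V$ inside $\OO_Z$, where $V^2$ still has dimension $h$. Choose a functional $\int\colon\OO_Z\to\C$ which is nonzero on the socle of each local ring. Let $W\subset\OO_Z$ be the orthogonal of $V^2$ for the perfect pairing $\int uu'$.

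Let $T\subset V_A$ be a general subspace of dimension $j\geq1$, and let $\partial$ be the Koszul differential on $\bigwedge T\otimes\OO_Z$. For a subspace $U\subset\OO_Z$ put
$$K(U)=\bigoplus_aK_a(U)=\ker\partial\cap\big({\textstyle\bigwedge} T\otimes U\big).$$

We need to evaluate cycles at a point $p\in A$. Let $\Lambda_p$ be the kernel of $T[[s]]\to\OO_{Z,p}$, and let $L_p=\Lambda_p/s\Lambda_p$. By Lemma \ref{curvilinear}, the module $T[[s]]$ has a basis $e_1,\dots,e_j$ with $\partial e_1=s$ and $\partial e_i=0$ for $i>1$. Then $\Lambda_p$ has basis $s^{\mu-1}e_1,e_2,\dots,e_j$, and the algebra of local cycles is $\bigwedge\Lambda_p/s^\mu\bigwedge T[[s]]$. So a cycle $c$ has a \emph{value} $c_p\in\bigwedge L_p$, and taking values is multiplicative. The local cycles of degree $a$ with value zero form a space of dimension $(\mu-1)\binom{j-1}{a}$.

Let $C(U)=\bigoplus_a C_a(U)$ be the image of $K(U)$ in $\bigoplus_{p\in A}\bigwedge L_p$, and let $E_{a,p}(U)$ be the image of $K_a(U)$ in $\bigwedge^aL_p$. Let $D_p$ be the image of $s^{\mu-1}T$ in $L_p$. If $\mu=1$, then $D_p=L_p=T$. If $\mu\geq2$, then $D_p$ is the line $\ker(L_p\to T)$. We say that $U\in\{V,W\}$ is \emph{bad} for $T$ if $D_p\subset E_{1,p}(U)$. The auxiliary choices change $V$ and $W$ only by units of $\OO_Z$, so symmetry applies to these objects. In particular, badness does not depend on $p$.

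\begin{lemma}\label{count}
For $U\in\{V,W\}$ put $n_a(U)=\dim K_a(U)-\binom{j-1}{a}(\dim U-|A|)$ and $n(U)=\sum_an_a(U)$. Then:
\begin{enumerate}
\item $n_a(U)\leq\dim C_a(U)$, and $n_1(U)\leq(j-1)|A|$.
\item $n(V)+n(U)\geq2^{j-1}(|A|+3)$.
\item If $V$ is bad, then $E_{1,p}(V)=L_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A general $x\in T$ has no zero on $\Gamma'$, and its annihilator is the sum of the socles at the points of $A$. This annihilator meets $V$ trivially because $|\Gamma'|\geq v$. It meets $W$ trivially because $V^2$ maps onto $\C^A$. So $\partial$ is injective on $(x\wedge\bigwedge T)\otimes U$, and
\begin{equation}\label{upper}
\dim K_a(U')\leq\binom{j-1}{a}\dim U'\quad\text{for every subspace }U'\subset U.
\end{equation}
This gives the second inequality. For the first, note that the kernel of $K_a(V)\to C_a(V)$ lies in $K_a(V_A)$, and $\dim V_A=v-|A|$. The elements of $W$ supported on $\Gamma'$ form a space of dimension $|\Gamma'|-h=\dim W-\mu|A|$. We apply \eqref{upper} to this space, and add $(\mu-1)\binom{j-1}{a}$ for each point of $A$.

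(2) Consider the form $\int[c\wedge\partial c']_j$ on $\bigwedge T\otimes\OO_Z$, where $[\ ]_j$ is the component of top degree. Its left and right kernels equal $\ker\partial$, so its rank is $2^{j-1}(\dim\OO_Z-|A|)$. The subspaces $\bigwedge T\otimes V$ and $\bigwedge T\otimes W$ are orthogonal. With $w=\dim W=\dim\OO_Z-h$, we obtain
$$\dim K(V)+\dim K(W)\geq2^j(v+w)-2^{j-1}(w+h-|A|).$$
That is, $n(V)+n(W)\geq2^{j-1}(v-h+3|A|)$. The space $K(V)$ is the same on $\Gamma$ as on $Z$. So the same argument on $\Gamma$, with the functional given by the $\omega_p$, yields $2n(V)\geq2^{j-1}(2v-d+3|A|)$. Now use $h\leq d-v$ and $2v-d+2|A|\geq3$.

(3) We may assume $\mu\geq2$. We have $\dim K_1(V)\geq jv-(h-|A|)$. By \eqref{upper} for $V_A$, the image of $K_1(V)$ in $T^A$ has dimension at least $j|A|+v-h>(j-2)|A|$. By symmetry, the image of each $E_{1,p}(V)$ in $T$ has dimension at least $j-1$. So $E_{1,p}(V)$ maps onto $L_p/D_p$.
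\end{proof}

\begin{lemma}\label{good}
Neither $V$ nor $W$ is bad.
\end{lemma}

\begin{proof}
We use induction on $j$. For $j=1$ we have $K_1=0$ by \eqref{upper}. Let $j\geq2$, and suppose that $V$ or $W$ is bad. If $V$ is not bad, put $U_0=W$. If $V$ is bad, let $U_0$ maximize $\dim C_1(U)$ among the $U\in\{V,W\}$ with $E_{1,p}(U)=L_p$. Let $U_1$ be the other one of $V,W$.

Take a general $r\in C_1(U_0)$, and let $\overline C(U)$ be the image of $C(U)$ in $\bigoplus_{p\in A}\bigwedge(L_p/\C r_p)$. We claim that
\begin{equation}\label{loss}
\dim\overline C(U)\geq n(U)-1\qquad\text{for }U\in\{V,U_1\}.
\end{equation}
Nothing is lost in degree $0$.

Let $a\geq2$. We show that $x\wedge-$ is injective on $E_{a,p}(U)$ for general $x\in D_p$. Otherwise some $c\in K_a(U)$ has value $c_p=x\wedge y\neq0$. Choose $\xi_1,\dots,\xi_{a-1}\in T^*$ general among the forms whose pull-back to $L_p$ kills $x$. Such pull-backs fill $(L_p/\C x)^*$. Contracting $c$ with the $\xi_i$ gives a cycle in $T'\otimes U$, where $T'=\ker\xi_1$, whose value is a nonzero multiple of $x$. If $\mu=1$, then $(\C x,T')$ is a general flag in $T$. If $\mu\geq2$, then $T'$ is general and $x$ spans its line $D_p$. In both cases $U$ is bad for $T'$, against the induction hypothesis. Since $D_p\subset E_{1,p}(U_0)$ and injectivity is an open condition, $r_p\wedge-$ is also injective on $E_{a,p}(U)$. Hence $\overline C_a(U)\simeq C_a(U)$.

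In degree one the kernel is $\Phi_U\,r$, where $\Phi_U=\{\phi\in\C^A\mid\phi r\in C_1(U)\}$. Suppose that $\Phi_U\neq0$. By symmetry it contains a unit of $\C^A$, so $E_{1,p}(U_0)\subset E_{1,p}(U)$ and $U$ is bad. One of $U,U_0$ is $V$, so $V$ is bad. Our choice of $U_0$ then gives $E_{1,p}(U_0)=L_p$ and $\dim C_1(U_0)\geq\dim C_1(U)$. The map $\phi\mapsto\phi r \bmod C_1(U)$ depends linearly on $r$, and its rank is maximal at our $r$. Differentiating in $r$, we get
$$\Phi_U\cdot\overline C_1(U_0)\subset\overline C_1(U),\quad\text{and likewise}\quad\Phi_{U_0}\cdot\overline C_1(U_0)\subset\overline C_1(U_0).$$
In particular $\dim\overline C_1(U)\geq\dim\overline C_1(U_0)$. If $\Phi_{U_0}=\C$, the latter is $\dim C_1(U_0)-1\geq n_1(U)-1$. If not, then by symmetry $\Phi_{U_0}$ separates the points of $A$. Then $\overline C_1(U_0)$ is a $\C^A$-module, so it has dimension $(j-1)|A|\geq n_1(U)$. This proves \eqref{loss}.

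Finally, lift $r$ to $\tilde r\in K_1(U_0)$, and let $c\in K(V)$ and $c'\in K(U_1)$. The cycle $[\tilde r\wedge c\wedge c']_j$ has its coefficient in $V^2W$, so its integral is zero. Cycles of top degree vanish on $\Gamma'$, and at $p\in A$ they form the socle, identified with $\bigwedge^jL_p$. Thus $\overline C(V)$ and $\overline C(U_1)$ are orthogonal for a perfect pairing on a space of dimension $2^{j-1}|A|$. This contradicts \eqref{loss} and Lemma \ref{count}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{hull}]
Let $R_l\subset V^2$ be spanned by the $x_ix_k$ with $1\leq i<k$ and $i\leq l$. We claim that $R_{t-1}$ contains every $x_ix_k$ with $1\leq i<k$. If not, then by symmetry $x_lx_{l+1}\notin R_{l-1}$ for all $l\leq t$. Put $h_l=\dim R_l/R_{l-1}$. By symmetry again, the $x_{l+1}x_k$ with $k\geq l$, $k\neq l+1$, span a space of dimension $h_l$ modulo $R_{l-1}$. This space maps onto $R_{l+1}/R_l$, with $x_lx_{l+1}$ in the kernel. So $h_1>\dots>h_t>0$, and $\dim R_t\geq t(t+1)/2>d$, which is absurd.

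Now take $T=V_A$. Suppose that $\mu=1$. For each $x\in T$ there is a quadric $x_0x+q(x_1,\dots,x_{v-1})$ through $\Gamma$. It has no square terms, so by the claim we may take $q=\sum c_{ik}x_ix_k$ with $1\leq i<t$ and $i<k$. This gives a cycle in $T\otimes V$ whose value at $p_0$ is a nonzero multiple of $x$. So $V$ is bad, contrary to Lemma \ref{good}.

Suppose that $\mu\geq2$, and lift the functions $x_i/x_0\in\OO_{Q,p_0}$ to $\C[[s]]$. A quadric $\sum_{i=1}^tx_i\ell_i$ through $\Gamma$ with all $\ell_i(p_0)=0$ gives a cycle with value in $D_{p_0}$. By Lemma \ref{good} the value is zero, which means that the quadric vanishes modulo $s^{\mu+1}$. This does not depend on the lifts, and by symmetry it holds with any $t$ of $x_1,\dots,x_{v-1}$ in place of $x_1,\dots,x_t$. By the claim, these quadrics span all quadrics through $\Gamma$ which are singular at $p_0$. Hence the coefficient of $s^\mu$ in a quadric through $\Gamma$ is a linear function of its differential at $p_0$. We can therefore correct the lifts by multiples of $s^\mu$ so that all the quadrics vanish modulo $s^{\mu+1}$. Then $\OO_{Q,p_0}$ maps onto $\C[s]/(s^{\mu+1})$, a contradiction.
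\end{proof}

%----------------------------------------------------------------
\section{Pencils of bounded genus}\label{pencils}

In this section and the next, $S$ is a minimal surface of general type, $K=K_S$ and $\chi=\chi(\OO_S)$. We fix $0<\eps<1$. The words ``bounded'' and ``large'', and the symbol $O(1)$, refer to constants depending only on $\eps$.

For a fibration $f\colon S\to B$, let $F$ be a general fiber, $g=g(F)$ and $b=g(B)$. Put $K_f^2=K^2-8(g-1)(b-1)$ and $\chi_f=\chi-(g-1)(b-1)$. We use the following known inequalities.

\begin{theorem}\label{slopes}
We have $K_f^2\geq\lambda\chi_f$, and hence $K^2\geq\lambda\chi-8(g-1)$, in each of these cases:
\begin{enumerate}
\item $\lambda=4-4/g$ \cite{X87};
\item $\lambda=24/7$, and $F$ is nonhyperelliptic of genus $4$ \cite{Ch93,Ko93};
\item $\lambda=4$, and $F$ is a plane quintic \cite[Theorem 3.1]{E17}.
\end{enumerate}
\end{theorem}

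We also use Xiao's method \cite{X87}, in a form close to \cite{YZ14}. Let $L\equiv K$ be a line bundle with sections, and let $F_1,F_2,\dots$ be general fibers. Write
$$|L-F_1-\dots-F_i|=|M_i|+Z_i\qquad(0\leq i\leq n),$$
where $Z_i$ is the fixed part and $n$ is the last index for which the system is nonempty. Let $d_i=M_i\cdot F$, and let $r_i$ be the dimension of the restriction of $H^0(M_i)$ to $F$. Then $h^0(L)=\sum r_i$, each $M_i$ is nef, and $Z_i\leq Z_{i+1}$. It follows that $M_i^2-M_{i+1}^2\geq d_i+d_{i+1}$ and $M_l^2\geq(n-l)d_l$. So for $0\leq l\leq n$ we have
\begin{equation}\label{xiao}
K^2\geq2\sum_{i\leq l}d_i+(n-l)d_l-4(g-1),\qquad K^2\geq(2g-2)n.
\end{equation}

\begin{lemma}\label{hodge}
Let $L$ be a nef divisor on a nonsingular projective surface, and let $U\subset H^0(L)$ have dimension $n$, where $n/2\leq L^2\leq5n$. Consider a covering family of irreducible curves, such that the restriction of $U$ to a general member $C$ has dimension at most $e$. If $n$ is large with respect to $e$, then $L\cdot C\leq10e$, the curve $C$ is a general fiber of a fibration, and all such families give the same fibration.
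\end{lemma}

\begin{proof}
Some nonzero section in $U$ vanishes on $\lfloor(n-1)/e\rfloor$ general members, so $L\cdot C\leq10e$. If $C'$ is a member of a second family, possibly the same one, the Hodge index theorem gives $(C+C')^2\leq(20e)^2/L^2<1$. Hence $C^2=C\cdot C'=0$, and the assertions follow.
\end{proof}

\begin{lemma}\label{ruled}
Let $n$ be large, and let $\Sigma\subset\P^n$ be an irreducible nondegenerate surface of degree $\delta\leq(2-\eps/3)n$. Then every point of $\Sigma$ lies on a rational curve in $\Sigma$ of degree at most $24/\eps$.
\end{lemma}

\begin{proof}
Let $H$ be a general hyperplane section on a resolution $\Sigma'$. By Clifford's theorem $\OO_H(H)$ is nonspecial, so $g(H)\leq\delta+1-n$ and $-K_{\Sigma'}\cdot H\geq2n-\delta\geq\eps n/3$. By the Miyaoka--Mori theorem \cite[II.5.8]{Kol96}, each point of $H$ lies on a rational curve of $H$-degree at most $4H^2/(-K_{\Sigma'}\cdot H)\leq24/\eps$. This proves the lemma for a general point, and we conclude by specialization.
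\end{proof}

The next theorem is an asymptotic statement of the kind predicted in \cite{R90}.

\begin{theorem}\label{pencil}
If $K^2\leq(4-\eps)\chi$ and $\chi$ is large, then $S$ has a fibration of bounded genus whose general fiber is hyperelliptic or trigonal.
\end{theorem}

\begin{proof}
Let $\varphi$ be the canonical map, with image $X\subset\P^N$, where $N=p_g-1\geq\chi-2$. By Noether's inequality, Lemma \ref{hodge} applies to $H^0(K)$. If $X$ is a curve, we apply it to the components of the fibers of $\varphi$. If $X$ is a surface and $\deg\varphi\geq2$, we apply it to the preimages of the curves of Lemma \ref{ruled}. In both cases we get a fibration of bounded genus for which $\varphi(F)$ is a point or a rational curve.

\medskip
\emph{Step 1: a threefold.} Suppose that $\varphi$ is birational. Let $\Gamma$ be the section of $X$ by a very general $\P^{N-2}$. It is symmetric, with $v=N-1$ and $d\leq K^2$. On a resolution of the base locus the canonical divisor is $M+Z$, with $M$ free and $Z\geq0$. Here $\Gamma$ is the divisor of a section $y$ of $M$ on a nonsingular curve $C\in|M|$, and it misses $Z=\{z=0\}$. Since $K_C=(2M+Z)|_C$, the residue theorem for $uz/y$, with $u$ a cubic form, gives the relation required in Theorem \ref{hull}.

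It follows that $X$ is not a component of the intersection of the quadrics containing it. So these quadrics contain an irreducible threefold $Y\supset X$, of degree $\delta$ say. Castelnuovo's bound for the number of conditions that $Y$ imposes on quadrics gives
$$3N+\min(\delta,2N-5)\leq h^0(2K)=K^2+\chi\leq(5-\eps)(N+2).$$
Hence $\delta\leq(2-\eps)N+10$. Moreover, $Y$ is nonsingular at a general point of $X$. Otherwise the irreducible curve $Y\cap\P^{N-2}$ would be singular along $\Gamma$, and a hyperplane through $N-2$ of these points would give $\delta\geq2N-4$.

\medskip
\emph{Step 2: the fibration.} Let $p\in X$ be very general, and put $e=\lfloor24/\eps\rfloor$. By Lemma \ref{ruled}, a general hyperplane through $p$ contains a curve of degree at most $e$ in $Y$ passing through $p$. So infinitely many irreducible curves of degree at most $e$ in $Y$ pass through $p$. A linear form vanishing to order greater than $e$ at $p\in Y$ vanishes on all of them, so their linear span has dimension less than $\binom{e+3}{3}$. Hence there is an irreducible surface $P\subset Y$ through $p$ whose span has bounded dimension. As $Y$ is nonsingular at $p$, the intersection $P\cap X$ contains a curve through $p$. Lemma \ref{hodge} gives a fibration of $S$ of bounded genus with $\varphi(F)\subset P$.

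Since $p$ is very general, $P$ is a general member of a family of surfaces which covers $X$, and therefore $Y$. Let $\Sigma$ be a general hyperplane section of $Y$. We apply Lemma \ref{hodge} on a resolution of $\Sigma$ to the curves $P\cap\Sigma$ and to those of Lemma \ref{ruled}. We find that the curves $P\cap\Sigma$ are the general fibers of a ruling. So they are rational, and they are nonsingular wherever $\Sigma$ is. In particular, $P$ is nonsingular at a general point of $\varphi(F)$.

On a resolution of $P$, a general hyperplane section $H$ is a nonsingular rational curve, so $h^0(H)=H^2+2$. By del Pezzo's theorem, $P$ is a birational projection of a rational normal scroll (possibly a cone or a plane) or of the Veronese surface. The curve $\varphi(F)$ lifts birationally to that surface.

\medskip
\emph{Step 3: the fiber.} We return to an arbitrary $\varphi$, and suppose that $F$ is neither hyperelliptic nor trigonal. Then $g\geq5$, and $F$ is not a plane quintic by Theorem \ref{slopes}. So $F$ has Clifford index at least $2$: every divisor $D$ with $h^0(D)\geq2$ and $h^1(D)\geq2$ has $\deg D\geq2h^0(D)$. In particular, $F$ has no $g^2_k$ with $k\leq5$.

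Use \eqref{xiao} with $L=K$. The second inequality shows that $r_0\geq2$. Let $l$ be the last index with $r_l\geq2$. If $d_i\geq2r_i$ for all $i\leq l$, then $K^2\geq4p_g-4(g-1)$, which is false. So $d_i<2r_i$ for some $i\leq l$. Then $h^1(M_i|_F)=1$, and $(d_i,r_i)$ is $(2g-2,g)$ or $(2g-3,g-1)$. Hence $\varphi|_F$ is given by $|K_F|$ or by $|K_F-x|$ for a point $x$. It is an embedding, so $\varphi$ must be birational and Step 2 applies.

In the scroll case the ruling has degree at least $4$ on $F$, so $\varphi(F)$ has four collinear points. Together with $x$ (or with any point, for $|K_F|$) they impose at most three conditions on $|K_F|$, and this gives a $g^2_5$. In the Veronese case $\varphi(F)$ has even degree, so it is a canonical curve with $g\leq6$, and $F$ has a $g^2_{g-1}$. Both cases are impossible.
\end{proof}

%----------------------------------------------------------------
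\section{Vertical fundamental groups and lower bounds}\label{vertical}

For a fibration $f\colon S\to B$, let $\VV$ be the image of $\pi_1(F)$ in $G=\pi_1(S)$. It is a normal subgroup, and $G/\VV$ is the orbifold fundamental group of $B$, with a cone point of order $m$ for each fiber of multiplicity $m$ \cite{X91}. We first treat infinite $\VV$, using von Neumann dimension and Atiyah's $L^2$ index theorem \cite{At76}.

The next proof is the classical proof of Clifford's theorem, with general points replaced by a Poisson process. For Poisson zero sets in the Fock space, compare \cite{CLP01}.

\begin{lemma}\label{clifford}
Let $\widehat F\to F$ be a connected unramified Galois cover with infinite group $\VV$. For a line bundle $D$ on $F$, let $h(D)$ be the $\VV$-dimension of the space of $L^2$ holomorphic sections of $D$ on $\widehat F$. If $0\leq\deg D\leq2g-2$, then $h(D)\leq\frac12\deg D$.
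\end{lemma}

\begin{proof}
All metrics are pulled back from $F$, which is given area $1$. Take a Poisson process of unit intensity on $\widehat F\times[0,\infty)$, with probability space $\Omega$. For an interval $I$, let $P_I\subset\widehat F$ be the projection of its points in $\widehat F\times I$. As $\VV$ is infinite, it acts ergodically on $\Omega$. Dimensions and traces are now taken over $L^\infty(\Omega)\rtimes\VV$. Thus a trace is the expected integral, or sum, of the diagonal of a kernel over a fundamental domain.

For any line bundle $D$, let $\HH_\tau$ be the random space of $L^2$ sections vanishing on $P_{[0,\tau]}$, and let $u(\tau)$ be its dimension. We claim that
\begin{equation}\label{poisson}
u(\tau)=\max(h(D)-\tau,0).
\end{equation}
Put $P=P_{(\tau,\tau+\delta]}$. Evaluation on $P$ becomes a bounded map to $\ell^2(P)$ if we divide the value at $x$ by the number of points of $P$ within distance $1$ of $x$. Since $\ell^2(P)$ has dimension $\delta$, we get $0\leq u(\tau)-u(\tau+\delta)\leq\delta$.

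Suppose that $u(\tau)>0$. By ergodicity $\HH_\tau\neq0$ almost surely. As $\widehat F$ is connected, the reproducing kernel $k$ of $\HH_\tau$ satisfies $k(x,x)>0$ almost everywhere. Fix $\eta>0$. Let $P'$ consist of the $x\in P$ with $k(x,x)\geq\eta$ and with no other point of $P$ within distance $1$. The Gram operator $\mathsf G$ of the normalized reproducing vectors at the points of $P'$ is bounded. Since $P$ is independent of $\HH_\tau$, and $\int|k(x,y)|^2dy=k(x,x)$, we have
$$\operatorname{tr}\mathsf G=\theta\delta+O(\delta^2),\qquad\operatorname{tr}\mathsf G^2\leq\operatorname{tr}\mathsf G+\delta^2/\eta,$$
where $\theta\to1$ as $\eta\to0$. These vectors are orthogonal to $\HH_{\tau+\delta}$. By Cauchy--Schwarz,
$$u(\tau)-u(\tau+\delta)\geq(\operatorname{tr}\mathsf G)^2/\operatorname{tr}\mathsf G^2=\theta\delta+O_\eta(\delta^2).$$
So the Lipschitz function $u$ has right derivative $-1$ wherever it is positive. This proves \eqref{poisson}.

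Now let $0<\tau_i<h(D_i)$ for $i=1,2$. Almost surely there are nonzero $L^2$ sections of $D_1$ and $D_2$ vanishing on $P_{[0,\tau_1]}$ and $P_{(\tau_1,\tau_1+\tau_2]}$ respectively. They are bounded, so their product is a nonzero $L^2$ section. By \eqref{poisson}, $h(D_1+D_2)\geq h(D_1)+h(D_2)$ whenever both terms on the right are positive.

The index theorem gives $h(D)-h(K_F-D)=\deg D-g+1$. We have $h(\OO_F)=0$ by the maximum principle, so $h(K_F)=g-1$. If $h(D)$ and $h(K_F-D)$ are positive, their sum is at most $g-1$, and the lemma follows. If one of them is zero, it follows from $0\leq\deg D\leq2g-2$.
\end{proof}

\begin{proposition}\label{small}
If $K^2<4\chi-4(g-1)$, then either $\VV=1$, or $\VV\simeq\Z/2$ and $F$ is hyperelliptic. Moreover, some subgroup of finite index in $G$ meets $\VV$ trivially.
\end{proposition}

\begin{proof}
Suppose that $\VV$ is infinite. We repeat the construction leading to \eqref{xiao} with the spaces $\HH_i$ of $L^2$ sections of $K-F_1-\dots-F_i$ on the universal cover. There are no nonzero $L^2$ holomorphic functions, so $\dim_G\HH_0\geq\chi$ by the index theorem.

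The fixed divisor of a nonzero $\HH_i$ is $G$-invariant, so it descends to a divisor $Z_i$ on $S$. The moving part $M_i$ is nef. Indeed, given a curve $C$, choose an $L^2$ section $s$ of $M_i$ which is not identically zero over $C$. Then $\log\sum_{\gamma\in G}|\gamma^*s|^2$ defines a semipositive singular metric on $M_i$ which restricts to $C$.

Restriction to the preimage of $F_{i+1}$ and Lemma \ref{clifford} give $\dim_G\HH_i/\HH_{i+1}\leq d_i/2$. Then \eqref{xiao} with $l=n$ yields $K^2\geq4\chi-4(g-1)$, a contradiction.

So $\VV$ is finite. If $G$ is infinite, a subgroup of finite index is a central extension of some $\Pi_{b'}$, $b'\geq1$, by the center of $\VV$. This extension splits over a further subgroup of finite index. This proves the last assertion, and shows that $\VV$ injects into the algebraic fundamental group. Our hypothesis implies $K_f^2<4\chi_f$. In that case, by \cite[Theorem 1]{X87}, the image of $\pi_1^{\rm alg}(F)$ in $\pi_1^{\rm alg}(S)$ is trivial, or it is $\Z/2$ and $F$ is hyperelliptic.
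\end{proof}

For the next two lemmas, assume that $K^2\leq(4-\eps)\chi$, that $\chi$ is large, that $g$ is bounded, and that $\VV=\langle z\rangle\simeq\Z/2$. Let $F'\to F$ be the corresponding \'etale double cover, and let $\C(B)(x)$ be the fixed field of the hyperelliptic involution. Vertical groups of hyperelliptic fibrations were studied by Xiao in \cite{X91}. We prove what we need directly.

\begin{lemma}\label{extension}
\begin{enumerate}
\item The cover $F'\to F$ is defined by the difference of two Weierstrass points. These points trace a reduced horizontal curve $W\subset S$ with $W\cdot F=2$, and $F'$ is given by $\sqrt\phi$ for some $\phi\in\C(B)(x)$.
\item For any such $\phi$, the divisor of $\phi$ is congruent modulo $2$ to a sum of $\nu$ nonmultiple fibers. Let $k$ be the number of multiple fibers. If $k=0$ and $\nu$ is odd, then $G\simeq\widetilde\Pi_b$. Otherwise $G\simeq\Pi_b(2^k)\times\Z/2$.
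\item If $g$ is even, then $G\simeq\Pi_b\times\Z/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Proposition \ref{small}, some finite \'etale cover $S'$ of $S$ has a fibration with general fiber $F'$. By Theorem \ref{pencil} and Lemma \ref{hodge} for $S'$, the curve $F'$ is hyperelliptic or trigonal. It has odd genus and a free involution. An involution of a plane quartic has fixed points. So does an involution of a trigonal curve of genus at least $5$, because it preserves a member of the unique $g^1_3$. Hence $F'$ is hyperelliptic. The free involution descends to $\P^1$, and its two fixed points there give the two Weierstrass points of $F$. The cover determines this pair, so the pair is invariant under monodromy. We take $\phi$ to be a polynomial in $x$ defining it.

(2) All multiple fibers are double, since $W\cdot F=2$. Remove finitely many fibers $F_i$, of multiplicities $m_i$, so that the rest $S^\circ\to B^\circ$ is smooth and $\sqrt\phi$ is \'etale over $S^\circ$. The monodromy of $\sqrt\phi$ identifies $\pi_1(S^\circ)/\pi_1(F')$ with $\pi_1(B^\circ)\times\langle z\rangle$. By the description of $G/\VV$, the group $G$ is obtained from this product by imposing relations $\gamma_i^{m_i}=z^{\nu_i}$. Here $\gamma_i$ is a loop around the $i$-th puncture and $\nu_i\in\{0,1\}$.

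If $m_i=2$, then $\nu_i=0$. Indeed, a bisection $x=\text{const}$ has a single branch at $F_i$, and on it $\phi$ is a pull-back from $B$. So the boundary of this branch, which is trivial in $G$, represents $\gamma_i^2$.

The meridian of a component $\Theta$ of $F_i$ of multiplicity $n$ represents $\gamma_i^nz^{\operatorname{ord}_\Theta\phi}$, and it is trivial in $G$. Hence $\operatorname{div}\phi\equiv\sum\nu_iF_i$ modulo $2$. With $\nu=\sum\nu_i$, the group $G$ is generated by the central involution $z$, the $\alpha_i,\beta_i$, and $k$ involutions $\gamma_i$, subject to $\prod[\alpha_i,\beta_i]\prod\gamma_i=z^\nu$. If $k>0$, we can absorb $z^\nu$ into $\gamma_1$. This proves (2).

(3) If $k>0$ or $\nu$ is odd, then $F\equiv2D$ for a divisor $D$. So $g-1=K\cdot D+D^2$ is even.
\end{proof}

\begin{lemma}\label{torsion}
We have $K^2\geq3\chi-O(1)$. If $g$ is odd, then $K^2\geq\frac72\chi-O(1)$.
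\end{lemma}

\begin{proof}
Theorem \ref{slopes}(1) for $S'$ gives $K^2\geq\big(4-\frac4{2g-1}\big)\chi-O(1)$, which suffices for $g\geq4$.

Let $g\leq3$. After an \'etale double base change if necessary, $\VV$ is a direct factor of $G$. So there is a $2$-torsion line bundle $\eta$ on $S$ defining $F'\to F$. We use the notation of \eqref{xiao} for $L=K+\eta$. We have $h^0(L)\geq\chi$ and $|K_F+\eta|=(g-2)g^1_2+W|_F$, so $Z_i\geq W$. By adjunction, $K\cdot W+W^2\geq-4$.

If $g=2$, then $h^0(L)=n+1$ and $K\equiv nF+W+Z$, with $Z\geq0$ vertical. So $K\cdot W\geq2n+W^2$, and then $K\cdot W\geq n-2$. Hence $K^2\geq2n+K\cdot W\geq3n-2$.

Let $g=3$. If $r_0=1$, then $K^2\geq4n\geq4\chi-4$. Otherwise let $l$ be the last index with $r_l=2$, and put $M=M_l$. Then $h^0(L)=n+l+2$ and $K\equiv M+W+lF+Z$, with $Z\geq0$ vertical. Also $M\equiv D+(n-l)F$, where $D\geq0$ and $D|_F\in g^1_2$. Since $W|_F\notin g^1_2$, some component of $W$ is not in $D$. As $M$ is nef, we get $M\cdot W\geq n-l$ and $M^2\geq2(n-l)$. Therefore
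$$K\cdot M\geq M^2+M\cdot W+2l\geq3n-l,\qquad2K\cdot W\geq M\cdot W+2l-4\geq n+l-4.$$
So $K^2\geq K\cdot M+K\cdot W+4l\geq\frac72(n+l)-2$.
\end{proof}

\begin{theorem}\label{lower}
For every $\eps>0$ there is $\chi_0$ such that each minimal surface of general type $S$ with $\chi\geq\chi_0$ satisfies $K^2\geq\big(\lambda(\pi_1(S))-\eps\big)\chi$.
\end{theorem}

\begin{proof}
We may assume that $\eps<1$ and $K^2\leq(4-\eps)\chi$. Take the fibration of Theorem \ref{pencil}. We show that $K^2\geq\lambda(G)\chi-O(1)$. If $\VV\neq1$, this follows from Proposition \ref{small} and Lemmas \ref{extension} and \ref{torsion}. If $\VV=1$ and there are no multiple fibers, then $G\simeq\Pi_b$, and we use Noether's inequality.

Let $\VV=1$, and let $m>1$ be the multiplicity of a fiber. By adjunction $m$ divides $g-1$. If $F$ is hyperelliptic, or trigonal with $g\geq5$, then its $g^1_2$ or $g^1_3$ is unique. By Tsen's theorem this pencil has a member defined over $\C(B)$, so $m=2$ or $m=3$ respectively. In the remaining cases $(g,m)$ is $(3,2)$ or $(4,3)$. Thus all multiplicities are equal, and $G\simeq\Pi_b(m^k)$. If $m=2$, then $g\geq3$. If $m=3$, then either $F$ is nonhyperelliptic of genus $4$, or $g\geq7$. Theorem \ref{slopes} gives the coefficients $8/3$ and $24/7$ respectively.
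\end{proof}

%----------------------------------------------------------------
\section{Key constructions and density theorem}\label{constructions}

Fix $b,k\geq0$ and a curve $B$ of genus $b$. We construct relatively minimal fibrations $S\to B$ of fixed genus $g\geq2$, depending on integers $n$ and $a$. Now $O(1)$ means bounded independently of $n$ and $a$. In each case $\chi\to\infty$ and $K^2/\chi$ tends to a limit in $(2,4)$.

Such surfaces are eventually minimal of general type. Indeed, once $p_g>g(2g-2)$, we have $K\equiv(2g-2)F+D$ with $D\geq0$. A horizontal $(-1)$-curve $E$ has multiplicity at most $2g-2$ in $D$, which would give $K\cdot E\geq0$. So the results of Section \ref{vertical} apply to them.

\begin{proposition}\label{twists}
For $G=\Pi_b$, $\Pi_b(2^k)$ and $\Pi_b(3^k)$, the ratios $K^2/\chi$ of minimal surfaces of general type with fundamental group $G$ are dense in $[2,4]$, $[8/3,4]$ and $[24/7,4]$ respectively.
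\end{proposition}

\begin{proof}
In the three cases let $(m,r)$ be $(2,3)$, $(2,4)$ and $(3,3)$, and put $k=0$ in the first. Let $u\colon B\to\P^1$ have degree $mn$ and be unramified over $2,-2,\infty$. Consider the cyclic cover $S_0$ of $\P^1\times B$ given by
$$w^m=x_0^{2r}+u\,x_0^rx_1^r+x_1^{2r}.$$
Its branch curve $R$ has bidegree $(2r,mn)$. It is nonsingular and ample, and hence irreducible. The fibers have genus $g=2,3,4$ respectively. The formulas for cyclic covers give $K_{S_0}^2=\kappa n+O(1)$ and $\chi(\OO_{S_0})=\kappa'n+O(1)$, where $(\kappa,\kappa')=(4,2)$, $(8,3)$, $(24,7)$.

The involution $\tau$ exchanging $x_0$ and $x_1$ has $2g-2$ fixed points on each nonsingular fiber. In the last two cases let $\zeta=e^{2\pi i/m}$, let $\rho$ multiply $x_1$ by $\zeta$, and let $\iota$ multiply $w$ by $\zeta$. On a nonsingular fiber $\rho$ and $\iota$ have fixed points, while $\rho\iota$ acts freely with order $m$. Let $H$ be the finite group generated by these automorphisms.

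Choose a small disc in $B$ over which $S_0\to B$ is smooth. Let $B'\to B$ be an $H$-cover, possibly disconnected, which is trivial outside the disc. We prescribe $2a$ branch points with monodromy $\tau$, and $k$ triples of branch points with monodromies $\rho\iota,\iota^{-1},\rho^{-1}$. Let $S\to B$ be the relatively minimal model of $(S_0\times_BB')/H$.

Over a point of type $\tau$, the fiber consists of a double elliptic curve and $2g-2$ reduced $(-2)$-curves. Each such point adds $2g-2$ to $K^2$, by the Hurwitz formula for $B'\to B$, and it adds $4g-4$ to the Euler number. The other $3k$ points contribute $O(1)$. Hence
$$K^2=\kappa n+4(g-1)a+O(1),\qquad\chi=\kappa'n+(g-1)a+O(1).$$
As $n\to\infty$ and $a/n\to y\in(0,\infty)$, the limits of $K^2/\chi$ fill $(\kappa/\kappa',4)$.

A monodromy with a fixed point gives a local section. So the multiple fibers are exactly the $k$ fibers of type $\rho\iota$, and they have multiplicity $m$. If $m=3$, then $F$ is not hyperelliptic, and $\VV=1$ by Proposition \ref{small}. If $m=2$, the curve of Weierstrass points agrees with $R$ outside the disc, so it is irreducible. Then $\VV=1$ by Lemma \ref{extension}(1). Thus $\pi_1(S)\simeq\Pi_b(m^k)$.
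\end{proof}

\begin{proposition}\label{doubles}
The ratios $K^2/\chi$ of minimal surfaces of general type with fundamental group $G$ are dense in $[3,4]$ for $G=\Pi_b\times\Z/2$. They are dense in $[7/2,4]$ for $G=\Pi_b(2^k)\times\Z/2$ and for $G=\widetilde\Pi_b$.
\end{proposition}

\begin{proof}
Put $g=2$ for the first group and $g=3$ for the others. Put $k=0$ except for the second group. We use a $\P^1$-bundle $Y\to B$ with a nonsingular bisection $Q=\{q=0\}$, a divisor $E=\{e=0\}$ of degree $2g-4$ on the fibers and disjoint from $Q$, and a sum $\Theta=\{\theta=0\}$ of $k$ fibers tangent to $Q$. They are chosen as follows.

For the first two groups, take $Y=\P(\OO\oplus\mathcal N)$, $q=x_1^2-\delta x_0^2$ and $e=x_0^{2g-4}$. Here $\delta\in H^0(\mathcal N^2)$ has at least $k$ zeros, all simple. Both $Q$ and $E$ are divisible by $2$ in $\operatorname{Pic}(Y)$.

For $\widetilde\Pi_b$, take the flat bundle on which $\alpha_1$ acts by $x\mapsto-x$, $\beta_1$ acts by $x\mapsto1/x$, and the other generators act trivially. Let $Q$ and $E$ come from $\{0,\infty\}$ and $\{1,-1\}$, so that $Q\equiv E\equiv-K_{Y/B}$. Lifts of the two involutions to $\mathrm{GL}_2$ anticommute, so the bundle has odd degree. Hence $Q+E$ is divisible by $2$, and so is the sum of $Q$ and a fiber.

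Let $C=\{\ell=0\}$ be a general member of the linear system of a fixed section plus $n$ fibers. Let $\{\psi=0\}$ be a sum of $a$ general fibers, where $n\to\infty$ and $a/n\to y\in(0,1)$. Let $S\to B$ be the relatively minimal model of the double cover
\begin{equation}\label{cover}
w^2=\theta\,q\,\big(\theta^3e\,\ell^4+c\,\psi^4q^2\big).
\end{equation}
Here $c$ is a section of the line bundle which makes the last factor homogeneous, general among those vanishing on the scheme $Q\cap\Theta$. That bundle has degree $2g-4$ on the fibers, and numerically it is a fixed class plus $4(n-a)$ fibers. So for large $n$ these sections cut out exactly $Q\cap\Theta$. The branch divisor lies in the even class $4\Theta+4C+Q+E$.

By Bertini's theorem, the singularities of \eqref{cover} away from $\Theta$ are the following.
\begin{itemize}
\item The $2n+O(1)$ points over $Q\cap C$ have type $w^2=q(\ell^4+q^2)$. They are simple elliptic, and each lowers $(K^2,\chi)$ by $(1,1)$.
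\item The $a$ points over $\ell=\psi=0$ have type $w^2=\ell^4+\psi^4$. They are simple elliptic, and each lowers $(K^2,\chi)$ by $(2,1)$.
\item The points over $e=\psi=0$ are nonsingular or of type $A_3$.
\end{itemize}
The minimal resolution has no vertical $(-1)$-curve away from $\Theta$. Indeed, a fiber contains at most one exceptional elliptic curve, which has multiplicity one and canonical degree at most $2$. The nonexceptional components are permuted transitively by the covering involution, so their canonical degree is nonnegative.

Near a fiber of $\Theta$, use $\delta$ as a coordinate on $B$, and substitute $\delta=s^2$, $x_1/x_0=sX$, $w=s^5w'$. At $s=0$ we obtain
$$w'^2=(X^2-1)\big(u_0+u_1(X^2-1)^2+u_2(X^2-1)^3\big),$$
with $u_0\neq0$ and $u_1,u_2$ general. This is a nonsingular curve of genus $3$, on which the deck transformation $(X,w')\mapsto(-X,-w')$ acts freely. So $S$ has a double fiber there. The singularity of the branch curve has a fixed topological type, so these fibers change the invariants by $O(1)$. There are no other multiple fibers: off $\Theta$, the right side of \eqref{cover} does not vanish identically on any fiber.

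Half the branch class has degree $g+1$ on the fibers, and it is a fixed class plus $2n$ fibers. The double cover formulas give $8(g-1)n+O(1)$ and $2gn+O(1)$ before the corrections, and so
$$K^2=(8g-10)n-2a+O(1),\qquad\chi=(2g-2)n-a+O(1).$$
As $y$ runs over $(0,1)$, the limits of $K^2/\chi$ fill $\big(4-\frac1{g-1},4\big)$.

It remains to find the group. Choose $\phi\in\C(Y)$ whose divisor modulo $2$ is $Q$ for the first two groups, and $Q$ plus a general fiber for the third. The order of $q$ is $2$ along the curve over $Q$, along the elliptic curves over $Q\cap C$, and along the reduced double fibers. It is $0$ along all other curves of $S$. So on $S$ the divisor of $\phi$ is even in the first two cases, and is one fiber modulo $2$ in the third.

In the first two cases $\sqrt\phi$ defines an \'etale double cover of $S$ which is nontrivial on $F$. In the third case we get such a cover after an \'etale double base change, on multiplying $\phi$ by a function from the base. Hence $\VV\neq1$. Proposition \ref{small} and Lemma \ref{extension}(2) now give $\pi_1(S)\simeq G$.
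\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem \ref{main}]
Only finitely many slopes occur with bounded $\chi$. So by Theorem \ref{lower} and the Bogomolov--Miyaoka--Yau inequality, all accumulation points of $\SL(G)$ lie in $[\sigma(G),3]$. If $\sigma(G)<1/2$, then $\SL(G)$ is dense in $[\sigma(G),1/2]$ by Propositions \ref{twists} and \ref{doubles}. It is dense in $[1,3]$ by \cite[Theorem 1.1]{TU19}.

Density in $[1/2,1]$ is proved in \cite{FL26}, and we add a short argument for completeness. Let $H$ be very ample on a surface with fundamental group $G$. Let $S$ be the fiber product of three double covers, branched along general members of $|2a_iH|$ with the $a_i$ large. Each successive cover has a nonsingular ample branch curve, so it preserves the fundamental group \cite{Co81}. The class $K_S$ is ample. As the $a_i$ grow proportionally, $K^2/\chi$ tends to
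$$\frac{8(a_1+a_2+a_3)^2}{(a_1+a_2+a_3)^2+a_1^2+a_2^2+a_3^2}.$$
These numbers are dense in $[4,6]$, which corresponds to Chern slopes in $[1/2,1]$.
\end{proof}

Theorem \ref{main} does not describe the slopes below $\sigma(G)$, which can accumulate only at $\sigma(G)$. For the first five rows of the table, the proof of Theorem \ref{lower} with $\eps=1/2$ gives $K^2\geq\lambda(G)\chi-c$ with an absolute constant $c$. For the last row it gives only an error term $o(\chi)$.

\begin{question}
Is there a constant $c$ such that $K^2\geq4\chi-c$ for every minimal surface of general type $S$ with $\lambda(\pi_1(S))=4$?
\end{question}

%----------------------------------------------------------------
\end{document}
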